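\documentclass[oneside]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dbs}{\overline{\partial}^{*}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\hP}{\widehat{\Phi}}

\begin{document}

\title{On the optimal smoothing exponent of the Bergman projection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smoothing properties, Bergman projection, hyperconvexity index, Friedrichs operator}
\subjclass[2020]{Primary 32A25; Secondary 32A36, 32W05.}

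\begin{abstract}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain with a negative plurisubharmonic function $\rho$ such that $-\rho\le C\delta_\Omega^\eta$. Thuc proved that the Bergman projection maps smooth multiples of conjugate holomorphic functions into $H^s(\Omega)$ for $s<\eta/2$. We show that the largest range depending on $\eta$ alone is $s\le\eta/(2(1-\eta))$, endpoint included, and that this range is optimal in $\C^n$ whenever $\eta\le1-1/n$. Optimality comes from domains whose boundaries contain a Cantor family of branching Riemann surfaces. On them, even the Friedrichs operator and the Bergman kernel fail to have higher regularity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain. We write $P_\Omega:L^2(\Omega)\to A^2(\Omega)$ for its Bergman projection, $K_\Omega$ for its Bergman kernel and $\delta_\Omega$ for the distance to the boundary. The norms of $L^2(\Omega)$ and of the Sobolev space $H^s(\Omega)$ are $\|\cdot\|$ and $\|\cdot\|_s$. For $0<\eta<1$, let $\mathcal D_n(\eta)$ be the class of such domains that admit a negative plurisubharmonic function $\rho$ with $-\rho\le C\delta_\Omega^\eta$. The supremum of the admissible $\eta$ is Chen's \emph{hyperconvexity index} of $\Omega$ \cite{Che17}. Throughout the paper,
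\[
\kappa=\frac{\eta}{1-\eta}.
\]

Herbig, McNeal and Straube \cite{HMS14} discovered that a Sobolev estimate for $P_\Omega$ makes it smoothing on conjugate holomorphic functions. Chen and Zeytuncu \cite{ChZe17} obtained a small gain for the Friedrichs operator $f\mapsto P_\Omega(\overline f)$ on every smoothly bounded pseudoconvex domain. Thuc \cite[Theorem 1.1]{Thu19} then proved that if $\Omega\in\mathcal D_n(\eta)$ and $0<s<\eta/2$, then for all $g\in C^\infty(\Ob)$ and $k\in\mathbb Z^+$,
\begin{equation}\label{smooth}
\|P_\Omega(fg)\|_s\le C_{\Omega,g,k,s}\int_\Omega|f|\,\delta_\Omega^k,\qquad \overline f\in A^2(\Omega).
\end{equation}
The exponent $\eta/2$ comes from the weighted estimate of Berndtsson and Charpentier \cite{BeCh00}. Our main result gives the exact range.

\begin{theorem}\label{main}
Let $n\ge2$, $0<\eta\le1-1/n$ and $s>0$. The following are equivalent.
\begin{enumerate}[\rm(a)]
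\item $s\le\dfrac{\eta}{2(1-\eta)}$.
\item The estimate \eqref{smooth} holds on every $\Omega\in\mathcal D_n(\eta)$, for all $g$ and $k$.
\item $P_\Omega$ is bounded on $H^s(\Omega)$ for every $\Omega\in\mathcal D_n(\eta)$.
\item $P_\Omega(\overline f)\in H^s(\Omega)$ for every $\Omega\in\mathcal D_n(\eta)$ and every $f$ holomorphic near $\Ob$.
\item $K_\Omega(\cdot,w)\in H^s(\Omega)$ for every $\Omega\in\mathcal D_n(\eta)$ and every $w\in\Omega$.
\end{enumerate}
For arbitrary $\eta\in(0,1)$, the estimate \eqref{smooth} holds on $\mathcal D_n(\eta)$ for all $n$ if and only if {\rm(a)} holds.
\end{theorem}

The known obstructions to Sobolev regularity come from worm domains, see Barrett \cite{Bar92}, Christ \cite{Chr96}, and Barrett and \c Sahuto\u glu \cite{BaSa12}. By Liu's computation \cite{Liu19}, Barrett's obstruction on a worm of Diederich--Forn{\ae}ss index $\eta$ begins at $s=\kappa$. This is twice the exponent in (a), so different domains are needed. Their construction is the main part of the paper.

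\begin{theorem}\label{neg}
Let $n\ge2$, $0<\eta<1$ and
\[
s>\max\Bigl\{\frac\kappa2,\ \kappa-\frac{n-1}{2}\Bigr\}.
\]
Then there are a smoothly bounded pseudoconvex domain $\Omega\subset\C^n$, a plurisubharmonic function $\rho$ with $C^{-1}\delta_\Omega^\eta\le-\rho\le C\delta_\Omega^\eta$, a function $f$ holomorphic near $\Ob$, and a point $w\in\Omega$ such that
\[
P_\Omega(\overline f)\notin H^s(\Omega)\quad\text{and}\quad K_\Omega(\cdot,w)\notin H^s(\Omega).
\]
\end{theorem}

The matching estimate needs no relation between $n$ and $\eta$.

\begin{theorem}\label{pos}
Let $0<\eta<1$ and $\Omega\in\mathcal D_n(\eta)$. There is $s_\Omega>\kappa/2$ such that, for $0\le s\le s_\Omega$, the projection $P_\Omega$ is bounded on $H^s(\Omega)$ and \eqref{smooth} holds.
\end{theorem}

\begin{remark}
Estimates above the level $1/2$ in terms of the Diederich--Forn{\ae}ss index go back to Kohn \cite{Koh99}, see also \cite{Har11,PiZa14}. These results require extra control of the defining functions. Liu and Straube \cite{LiSt} proved that index one gives all Sobolev estimates when the Levi eigenvalues are comparable. Theorem \ref{pos} needs neither assumption, and it uses only a one-sided bound for $\rho$.
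\end{remark}

\begin{remark}
For fixed $n$ and $\eta>1-1/n$, Theorems \ref{neg} and \ref{pos} place the optimal exponent between $\kappa/2$ and $\kappa-(n-1)/2$. We do not determine it in this case.
\end{remark}

The function $\rho$ enters the proof of Theorem \ref{pos} through an inequality on the boundary. Let $r$ be a defining function of $\Omega$ that equals twice the signed distance near $\partial\Omega$. With subscripts denoting derivatives, $\sum|r_j|^2=1$ there. Let $\mathcal N$ be the compact set of unit complex tangent vectors of $\partial\Omega$ on which the Levi form vanishes, and put
\[
\omega=-\sum_{j,k}r_{j\bar k}\,r_k\,dz_j .
\]
Up to sign, this is the $(1,0)$-part of the D'Angelo form. For a smooth $(1,0)$-form $\beta$ and $X\in\C^n$, set
\[
\mathcal H_\beta(X)=\re\sum_{j,k}\frac{\partial\beta_j}{\partial\overline z_k}X_j\overline{X_k},\qquad Q_\beta(X)=\mathcal H_\beta(X)-|\beta(X)|^2 .
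\]

\begin{proposition}\label{bdry}
If $\Omega\in\mathcal D_n(\eta)$ and $0<a<\kappa$, then there is a real function $\phi\in C^\infty(\Ob)$ such that $Q_{a\omega+\partial\phi}\ge0$ on $\mathcal N$.
\end{proposition}

When $-\rho$ is a power of the modulus of a smooth defining function, this inequality is due to Liu \cite{Liu19} and Yum \cite{Yum21}, see also \cite{AdYu21}.

The paper is arranged as follows. Theorem \ref{neg} is proved in Section \ref{sneg} and Proposition \ref{bdry} in Section \ref{sbdry}. Section \ref{spos} contains the proofs of Theorems \ref{pos} and \ref{main}.

\section{Proof of Theorem \ref{neg}}\label{sneg}

The boundary of a worm contains an annulus whose holonomy is a single contraction. We use instead a surface with $m$ handles, each carrying a different contraction of ratio $1/\Lambda$. A wave packet continued through $k$ handles then splits into $m^k$ almost orthogonal packets of frequency $\Lambda^k$. The resulting factor $m^{k/2}$ is what lowers the exponent.

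We first record a consequence of Kohn's theorem (\cite{Koh73}, \cite[Chapter 5]{Str10}). That theorem states that on a smoothly bounded pseudoconvex domain, given $s\ge0$, there is $t_0>0$ such that the Bergman projection $P_{t_0}$ and the $\db$-Neumann operator $N_{t_0}$ for the weight $e^{-t_0|z|^2}$ are bounded on $H^\sigma$ for $0\le\sigma\le s+2$.

\begin{lemma}\label{kohn}
The elements of class $H^{s+2}$ are dense in $H^s\cap A^2$ and in $H^s\cap(A^2)^\perp$. Every $A\in H^{s+2}\cap(A^2)^\perp$ equals $\dbs v$ for some $v\in\operatorname{Dom}\dbs$ with $\|v\|\le C\|A\|$ and $\|v\|_{s+1}\le C\|A\|_{s+2}$.
\end{lemma}

\begin{proof}
For the density, apply the projections $P_{t_0}$ and $e^{-t_0|z|^2}(I-P_{t_0})e^{t_0|z|^2}$ to smooth approximations. For the second claim, take $v=e^{-t_0|z|^2}N_{t_0}\db(e^{t_0|z|^2}A)$.
\end{proof}

The parameters below are chosen in the order $\Lambda,J,L,\ve,\mu$.

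\subsection{A flat bundle}
Write the points of $\C^{n-1}$ as $\zeta=(\tau,z')\in\C\times\C^{n-2}$, and put
\[
x=(\re\tau,z'),\qquad y=\im\tau-|z'|^2 .
\]
The variable $x$ ranges over the Heisenberg group, which is $\mathbb R$ if $n=2$. Its left translations extend to complex affine maps of $\C^{n-1}$ that preserve $y$ and $\partial/\partial\tau$. Let $d$ be the left invariant Kor\'anyi distance, $d(x,0)^2=\bigl|\re\tau+i|z'|^2\bigr|$. The ball $B_a=\{d(x,0)<a\}$ has volume $ca^{2n-2}$, and
\begin{equation}\label{tau}
|\tau|\ge\max\{d(x,0)^2,y\}\qquad\text{if }y\ge0 .
\end{equation}

For a small $c_n>0$ and large $\Lambda$, put
\[
m=\lfloor c_n\Lambda^{\min\{\kappa,n-1\}}\rfloor,\qquad q=12\Lambda^\kappa,\qquad M=\frac{2(2m+q+1)}{m-1}.
\]
The dilation $(\tau,z')\mapsto(\tau/\Lambda,z'/\sqrt\Lambda)$ divides $d^2$ and $y$ by $\Lambda$. By a packing argument, we can compose it with translations to get maps $\gamma_1,\dots,\gamma_m$ such that the sets $\gamma_j(\overline{B_2})$ are pairwise disjoint subsets of $B_1\setminus\overline{B_{1/2}}$. We have $M\sqrt m\le C\Lambda^{\kappa-\min\{\kappa,n-1\}/2}$ with $C$ independent of $\Lambda$. By the hypothesis on $s$, we may fix $\Lambda$, and then an integer $J$, so that $m\ge2$, $\Lambda^\kappa\ge2$ and
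\begin{equation}\label{param}
M\sqrt m<\Lambda^s,\qquad mM<\Lambda^{J-2n}.
\end{equation}

For a word $I=(i_1,\dots,i_k)$ in the letters $1,\dots,m$, let $|I|=k$, $I^-=(i_1,\dots,i_{k-1})$, $\gamma_I=\gamma_{i_k}\circ\dots\circ\gamma_{i_1}$ and $x_I=\gamma_I(0)$. The balls $\gamma_I(B_{1/2})$, for words of all lengths, are pairwise disjoint. Hence
\begin{equation}\label{sep}
d(x_I,x_{I'})^2\ge\tfrac14\max\{\Lambda^{-|I|},\Lambda^{-|I'|}\},\qquad I\ne I'.
\end{equation}

Next consider the curve $w_2^2=w_1(w_1^m-1)^2+b$ in $\C^2$. For $b=0$ it is an immersed copy of $\C$ with $m$ nodes. For small $b>0$ it is smooth, and in fixed bidisc coordinates at each node it has the form $\zeta_+\zeta_-=e^{-L}$, where $L\to\infty$ as $b\to0$. So it is the union of a compact connected surface $Y$ with $2m+1$ boundary circles, $m$ \emph{necks} $[0,L]\times\mathbb T$, and one \emph{end} $[0,\infty)\times\mathbb T$. Here $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $t+i\theta$ is a holomorphic coordinate on each cylinder. As $L\to\infty$, the surface $Y$ and these coordinates near $\partial Y$ converge smoothly, so elliptic estimates on $Y$ are uniform in $L$. Let $S$ be the open surface obtained by shortening the end to $[0,L/q)\times\mathbb T$. We write $w$ for a point of $S$ or a local coordinate.

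Let $\mathcal X\to S$ be the bundle with fibre $\C^{n-1}$ that is a product over $Y$, over the end and over each neck, with the following gluings. At $t=0$ we use the identity. At $t=L$ on the $j$th neck, the point $\zeta$ over the neck is identified with the point $\gamma_j\zeta$ over $Y$. A \emph{density of weight $a$} on $\mathcal X$ is given by a function in each of these trivializations, which is multiplied by $\Lambda^{-a}$ whenever $y$ is multiplied by $\Lambda^{-1}$.

Holomorphic vector bundles on an open Riemann surface are trivial, and $H^1(S,\mathcal O)=0$ (see \cite[\S\S26, 30]{For81}). So the affine bundle $\mathcal X$ is biholomorphic to $S\times\C^{n-1}$. Choose a holomorphic vector field $\Xi$ along $S\subset\C^2$ that is transversal to $S$. For small $c$, the map $(w,\zeta)\mapsto(w+c\zeta_1\Xi(w),\zeta_2,\dots,\zeta_{n-1})$ embeds a neighborhood of any given compact subset of $S\times\C^{n-1}$ in $\C^n$. It therefore suffices to construct $\Omega\Subset\mathcal X$.

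\subsection{The domain}
Let $S^*$ be obtained from $Y$ by attaching the end and, at each of the other $2m$ circles, a separate copy $[0,L)\times\mathbb T$ of the adjacent neck. On $S^*$ we always measure $t$ from $Y$. The natural map $S^*\to S$ covers each neck twice, and the trivialization over $Y$ extends to the pullback of $\mathcal X$.

We need three smooth functions $\Phi_i\ge0$ on $S^*$ with $\Delta\Phi_i\ge c\,\Phi_i$ on compact sets. On the necks, let $\Phi_0=0$ for $t\ge1$ and $\Phi_0=e^{-4/(1-t)}$ for $\frac12\le t<1$. On the rest of $S^*$ there is a strictly subharmonic function that exceeds $1$ on $Y$ and on the end, and is less than $-1$ on the circles $t=\frac12$ of the necks. It is a small perturbation of a linear function of the harmonic measure of the outer circle of the end. We join it to $e^{-4/(1-t)}$ by a regularized maximum, and this defines $\Phi_0$. Define $\Phi_1$ in the same way, with $t/(L-1)$ in place of $t$ on the necks. Finally, let $\Phi_2=e^{-4/(t+1-L/q)}$ on the part $t>L/q-1$ of the end, and $\Phi_2=0$ elsewhere.

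Choose smooth functions $b_0(x),b_1(x)\ge0$ as follows. The zero set of $b_0$ is $\overline{B_1}$, and $b_0=1$ outside $B_2$. The zero set of $b_1$ is a closed ball containing $B_2$ and all $\gamma_j^{-1}(B_1)$. Regard
\[
b_0(x)\Phi_0(w)+b_1(x)\Phi_1(w)+\Phi_2(w)
\]
as a density of weight one over $S^*$, and sum over the sheets of $S^*\to S$. This gives a smooth density $\Phi\ge0$ on $\mathcal X$. The set $\Sigma=\{y=0,\ \Phi=0\}$ is compact.

Let $\varpi$ be a strictly plurisubharmonic exhaustion of $\mathcal X$. We take it negative on the part of $\{0\le y\le\Phi\}$ lying over some compact connected subset of $\{y=0\}$ that contains $\Sigma$. In this section we put
\[
r=\ve\Phi-y .
\]
We work on $\{\varpi\le2\}$, in finitely many of the charts above. A smooth function $F\ge0$ satisfies $|\nabla F|^2\le CF$ locally. Applying this to each factor, we get
\[
\Delta_w\Phi\ge c\,\Phi,\qquad|\nabla\Phi|^2+|\nabla_x\nabla_w\Phi|^2\le C\Phi .
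\]
Thus, on a $(1,0)$-vector with base component $a$ and fibre component $Z$,
\begin{align*}
\partial\db r&\ge|dz'|^2+c\ve\Phi|a|^2-C\ve\sqrt\Phi\,|a||Z|-C\ve|Z|^2\ge|dz'|^2+\tfrac c2\ve\Phi|a|^2-C'\ve|Z|^2,\\
|Z|^2&\le C(|dz'|^2+|\partial y|^2)\le C'\bigl(|dz'|^2+|\partial r|^2+\ve^2\Phi|a|^2+\ve^2|Z|^2\bigr).
\end{align*}
Fixing $\ve>0$ small enough, we obtain
\begin{equation}\label{levi}
\partial\db r+|\partial r|^2\ge c\,(|Z|^2+\Phi|a|^2).
\end{equation}
So $\{r=0\}$ is pseudoconvex, and strictly so outside $\Sigma$. For a generic $c_0\in(0,1)$, the hypersurfaces $\{r=0\}$ and $\{\varpi=c_0\}$ meet transversally, at points where both are strictly pseudoconvex. We round this corner of $\{r<0,\ \varpi<c_0\}$ by a regularized maximum of strictly plurisubharmonic defining functions. Let $\Omega$ be the component whose boundary contains $\Sigma$. It is smoothly bounded and pseudoconvex, it is strictly pseudoconvex outside $\Sigma$, and it agrees with $\{r<0\}$ near $\Sigma$.

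\begin{lemma}\label{index}
If $L$ is large, then $\Omega$ has a plurisubharmonic function $\rho$ with $C^{-1}\delta_\Omega^\eta\le-\rho\le C\delta_\Omega^\eta$.
\end{lemma}

\begin{proof}
We first construct a positive $C^{1,1}$ density $h(w,x)$ of weight $-\kappa$ such that $\Delta_wh\le-c<0$ almost everywhere near $\Sigma$.

Choose a smooth $\chi(x)$ with values in $[1/m,1]$, equal to $1$ on $\overline{B_1}$ and to $1/m$ outside $B_2$. Define a continuous density of weight $-\kappa$ by
\[
h_0=\begin{cases}
\chi(x)&\text{over }Y,\\
(1-u)\chi(x)+\Lambda^{-\kappa}u\,\chi(\gamma_jx)+\Lambda^{-\kappa}u(1-u)&\text{over the $j$th neck, }u=t/L,\\
\chi(x)(1-u/4-u^2/4)&\text{over the end, }u=qt/L.
\end{cases}
\]
Then $h_0\ge c$, and $\partial_t^2h_0\le-cL^{-2}$ on the cylinders, with $c>0$ independent of $L$. For each circle $\Gamma\subset\partial Y$, let $a_\Gamma(x)=O(1/L)$ be the outward slope of $h_0$ at $\Gamma$, in the trivialization over $S^*$.

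Let $x\in\overline{B_1}$. Then $La_\Gamma(x)$ equals $2\Lambda^{-\kappa}-1\le0$ at the initial circle of a neck, $\Lambda^\kappa\chi(\gamma_j^{-1}x)$ at the terminal circle of the $j$th neck, and $-q/4$ at the end. At most one of the points $\gamma_j^{-1}x$ lies in $B_2$. Therefore
\begin{equation}\label{flux}
L\sum_\Gamma a_\Gamma(x)\le2\Lambda^\kappa-q/4<0,\qquad x\in\overline{B_1}.
\end{equation}

Close up $Y$ by gluing in discs with coordinates $e^{-t-i\theta}$. Let $\sigma$ be a smooth probability measure that is positive on $Y$ and supported in $Y\cup\{t\le\frac12\}$. Solve $\Delta G_\Gamma=2\pi\sigma-d\theta|_\Gamma$ on the closed surface. We may assume that $|G_\Gamma|\le C$, and that $|\nabla G_\Gamma|\le Ce^{-t}$ in the cylindrical coordinates, uniformly in $L$. Cut off $\sum a_\Gamma(x)G_\Gamma$ between $t=L/(4q)$ and $t=L/(2q)$, and add it to $h_0$. The jumps of the normal derivative cancel, so the sum $h$ is $C^{1,1}$. Moreover $h=h_0+O(1/L)$ and
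\[
\Delta_wh=2\pi\Bigl(\sum_\Gamma a_\Gamma(x)\Bigr)\sigma+\partial_t^2h_0+O(L^{-3}),
\]
where the last two terms occur only on the cylinders. Over the support of $\sigma$ we have $\Phi_0>0$, so the points of $\Sigma$ there have $x\in\overline{B_1}$. By \eqref{flux}, $h$ has the required properties when $L$ is large.

Since $\eta=\kappa(1-\eta)$, the product $U=(-r)^\eta h^{1-\eta}$ is a function on $\Omega$. We have
\[
-\frac{\partial\db U}{U}=\eta\frac{\partial\db r}{-r}-(1-\eta)\frac{\partial\db h}{h}+\eta(1-\eta)\Bigl|\frac{\partial r}{r}-\frac{\partial h}{h}\Bigr|^2 .
\]
Here $-\partial\db h\ge c|a|^2-C(|Z|^2+\Phi|a|^2)$, and
\[
\frac{|\partial r|^2}{-r}\le2|r|\Bigl|\frac{\partial r}{r}-\frac{\partial h}{h}\Bigr|^2+C|r|(|a|^2+|Z|^2).
\]
Together with \eqref{levi}, this shows that $-U$ is plurisubharmonic where $|r|$ is small. So $\rho_0=\max\{-U,-c\}$ is plurisubharmonic on $\Omega$ for small $c>0$. It satisfies $-\rho_0\gtrsim\delta_\Omega^\eta$, with the reverse inequality in a neighborhood $O$ of $\Sigma$.

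Near the compact set $\partial\Omega\setminus O$ there is a strictly plurisubharmonic defining function $r_1$. Take a smooth $\chi_1\ge0$ that vanishes near this set and equals $1$ outside a small neighborhood of it. For small $c>0$, the function $\rho_1=\max\{r_1-2c\chi_1,-c\}$ extends by $-c$ to a plurisubharmonic function on $\Omega$. It satisfies $-\rho_1\gtrsim\delta_\Omega$, with the reverse inequality near $\partial\Omega\setminus O$. Take $\rho=\max\{\rho_0,-(-\rho_1)^\eta\}$.
\end{proof}

\subsection{An equation on a tree}
We form a Riemann surface $\mathcal T$ from copies $Y_I$ of $Y$, one for each word $I$, by joining $Y_I$ to $Y_{Ij}$ with a copy of the $j$th neck. To each remaining circle we attach the adjacent cylinder of $S^*$, with length $l=L/q$ for the end and $l=L-\frac12$ for a neck. We call these cylinders \emph{caps}. The \emph{star} of $I$ is the union of $Y_I$ and its $2m+1$ adjacent cylinders.

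\begin{lemma}\label{tree}
The following holds for all large $L$. Let $\hP\ge0$ be a smooth function on $\mathcal T$ that vanishes outside the caps. Assume that on each cap it is a nondecreasing function of $t$, equal to zero for $t\le l-1$. Then for $\lambda>0$ there are smooth functions $v_\lambda$ on $\mathcal T$ such that:
\begin{enumerate}[\rm(i)]
\item $\psi_\lambda=e^{2\lambda\hP}\partial v_\lambda$ is a holomorphic $1$-form;
\item $|(\lambda\partial_\lambda)^j\psi_\lambda|+|(\lambda\partial_\lambda)^j(e^{2\lambda\hP}v_\lambda)|\le CM^{|I|}$ on the star of $I$, for $0\le j\le J$;
\item if the last letter of $I$ is $1$, then $i\oint\psi_\lambda\ge cM^{|I|}$, where the integral is taken around the end attached to $Y_I$.
\end{enumerate}
The constants $c,C>0$ do not depend on $I$ or $\lambda$.
\end{lemma}

\begin{proof}
The unknowns are the restrictions $v_I\in H^1(Y)$ of $v_\lambda$ to $Y_I$. We extend them harmonically to the necks. On a cap, boundary values $\sum a_\nu e^{i\nu\theta}$ are extended by
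\begin{equation}\label{cap}
v=\sum_\nu\frac{a_\nu}{\omega_\nu}e^{-\nu t+i\nu\theta}\int_t^le^{2\nu u-2\lambda\hP(u)}du,\qquad \omega_\nu=\int_0^le^{2\nu u-2\lambda\hP(u)}du .
\end{equation}
Then the form
\begin{equation}\label{psi}
e^{2\lambda\hP}\partial v=-\frac12\sum_\nu\frac{a_\nu}{\omega_\nu}e^{\nu(t+i\theta)}\,d(t+i\theta)
\end{equation}
is holomorphic, and the $\nu$th Fourier coefficient of $-\partial_tv$ at $t=0$ is $(\nu+1/\omega_\nu)a_\nu$.

The functions $(\lambda\partial_\lambda)^je^{-\lambda p}$ are bounded uniformly in $p\ge0$. So $\omega_\nu$ is the sum of $\int_0^{l-1}e^{2\nu u}du$ and a nonnegative term, and this term and its $\lambda\partial_\lambda$-derivatives are $O(\int_{l-1}^le^{2\nu u}du)$. For large $l$ it follows that
\begin{equation}\label{modes}
\frac1{\omega_0}=\frac1l+O(l^{-2}),\qquad\nu+\frac1{\omega_\nu}=|\nu|+O(e^{-3|\nu|l/2})\quad(\nu\ne0).
\end{equation}
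The errors obey the same bounds after up to $J+1$ applications of $\lambda\partial_\lambda$, uniformly in $\lambda$ and $\hP$. Hence, at each circle of $\partial Y_I$, the extension satisfies
\begin{equation}\label{dtn}
-\partial_tv=|\partial_\theta|v_I+l^{-1}\bigl(\langle v_I\rangle-\langle v_{I'}\rangle\bigr)+\mathcal R(v_I,v_{I'}).
\end{equation}
Here $\langle\cdot\rangle$ is the mean over the relevant circle. For a neck, $l=L$ and $I'$ is the word at its other side. For a cap, $v_{I'}=0$. The operator $\mathcal R:H^{1/2}\times H^{1/2}\to H^{-1/2}$ and its $\lambda\partial_\lambda$-derivatives have norm $O(L^{-2})$.

The extended function is harmonic near $Y_I$ exactly when
\begin{equation}\label{weak}
\int_Y\nabla v_I\cdot\nabla\overline u+\int_{\partial Y}(-\partial_tv)\,\overline u\,d\theta=0\qquad\text{for all }u\in H^1(Y).
\end{equation}
Let $H'\subset H^1(Y)$ consist of the functions with mean zero on the circle that bounds the end. Write $v_I=c_I+L^{-1/2}u_I$ with $c_I\in\C$ and $u_I\in H'$. The form $\int_Y|\nabla u|^2+\int_{\partial Y}\overline u\,|\partial_\theta|u$ is coercive on $H'$, uniformly in $L$. We insert \eqref{dtn} in \eqref{weak}, and test first with $u\in H'$ and then with $u=1$. This turns \eqref{weak} into the equivalent system
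\begin{equation}\label{system}
u_I=\mathcal E_I,\qquad(2m+q)c_I-c_{I^-}-\sum_{j=1}^mc_{Ij}=\mathcal E_I',
\end{equation}
where $c_{I^-}=0$ for the empty word. Here $\mathcal E_I$ and $\mathcal E'_I$ are linear in the unknowns $(c,u)$ at $I$ and its neighbors. They and their $\lambda\partial_\lambda$-derivatives have norm $O(L^{-1/2})$.

We solve \eqref{system} through the fixed point problem $c_\emptyset=0$, $u_I=\mathcal E_I$ and
\[
c_{I1}=M^{|I|+1},\qquad c_{Ij}=\frac{(2m+q)c_I-c_{I^-}-M^{|I|+1}-\mathcal E'_I}{m-1}\quad(2\le j\le m).
\]
In the norm $\sup_IM^{-|I|}\max\{|c_I|,\|u_I\|_{H^1}\}$, the linear part has norm at most
\[
\frac{2m+q+1}{(m-1)M}+O(L^{-1/2})\le\frac34 .
\]
So there is a solution, and it is bounded in this norm together with its first $J$ derivatives $\lambda\partial_\lambda$, uniformly in $\lambda$.

This proves (i). Near $Y_I$ and on the necks, (ii) follows from interior estimates and the maximum principle. On the caps it follows from \eqref{cap}--\eqref{modes}. For the term $e^{2\lambda\hP}v$ with $t\ge l-1$, note that $\hP(u)-\hP(t)\ge0$ in the integral in \eqref{cap}; for $t\le l-1$ use the maximum principle again. Finally, \eqref{psi} gives $i\oint\psi_\lambda=\pi c_I/\omega_0$ on the end. As $\omega_0\le l$, we get (iii).
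\end{proof}

We now fix $L$ so that Lemmas \ref{index} and \ref{tree} apply.

\subsection{A singular form}
Let $\Pi:\mathcal T\times\C^{n-1}\to\mathcal X$ be the local biholomorphism given over the star of $I$ by $(w,\zeta)\mapsto(w,\gamma_I\zeta)$, in the trivialization over $S^*$. Let $\{e_I\}$ be a partition of unity on $\mathcal T$, with $e_I$ supported in the star of $I$, that varies only in the middle of the necks and does so in the same way on each. Take a smooth cut-off $\Theta$ with compact support in $\{x\in B_1,\ |y|<y_0\}$ that equals $1$ near $\{x\in\bigcup\gamma_j(\overline{B_2}),\ y=0\}$. For $|I|\ge2$ put
\[
\Theta_I=\Theta\circ\gamma_{I^-},\qquad\chi_I=e_I(w)\Theta_I(\zeta).
\]
By \eqref{tau},
\begin{equation}\label{one}
\Theta_I=1\quad\text{where } y\ge0\text{ and }|\tau|\le c\Lambda^{|I|}.
\end{equation}

On the support of $\chi_I$, the points $\gamma_{I^-}x$, $\gamma_Ix$ and $\gamma_{Ij}x$ lie in $B_1$, where $b_0=b_1=0$. If $i$ is not the last letter of $I$, then $b_0=1$ and $b_1=0$ at $\gamma_i^{-1}\gamma_Ix$. Consequently
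\[
r\circ\Pi=\Lambda^{-|I|}(\hP(w)-y)\qquad\text{on the support of }\chi_I .
\]
Here $\hP$ equals $\ve\Lambda^{|I|}\Phi_2$ on the end attached to $Y_I$, equals $\ve\Lambda^{|I|-1}\Phi_0(L-t)$ on its other caps, and vanishes off the caps. Thus $\hP$ does not depend on $x$, and Lemma \ref{tree} applies to it. Choose $y_0$ small. Then the part of the support of $\chi_I$ where $y\ge\hP$ stays away from the outer circles of the caps, and $\Pi$ maps it into the neighborhood of $\Sigma$ where $\Omega=\{r<0\}$.

Fix $\alpha\in C_0^\infty(1,2)$ with $\alpha\ge0$ and $\alpha\not\equiv0$. Let $\mu\ge1$, and let $dz'$ now denote $dz'_1\wedge\dots\wedge dz'_{n-2}$. On $\{y\ge\hP\}$ define
\begin{align*}
\Psi&=\Bigl(\int\alpha(\lambda/\mu)\,e^{i\lambda\tau}\psi_\lambda\,\frac{d\lambda}{\mu}\Bigr)\wedge d\tau\wedge dz',\\
V&=2i\Bigl(\int\alpha(\lambda/\mu)\,e^{i\lambda\tau+2\lambda\hP}v_\lambda\,\frac{d\lambda}{\mu}\Bigr)\,\partial(y-\hP)\wedge dz' .
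\end{align*}
Since $2i\,\partial(y-\hP)\wedge dz'=(d\tau-2i\,\partial\hP)\wedge dz'$, differentiation gives
\begin{equation}\label{PV}
\db\Psi=0,\qquad\partial V=\Psi,\qquad\partial(y-\hP)\wedge V=0 .
\end{equation}
By Lemma \ref{tree}(ii) and integration by parts in $\lambda$, both integrals are bounded over the star of $I$ by
\begin{equation}\label{decay}
CM^{|I|}(1+\mu|\tau|)^{-J},
\end{equation}
with $C$ independent of $\mu$. The same is true of their $\tau$-primitives, which are obtained by inserting powers of $1/(i\lambda)$.

Let $\Pi_*$ denote the sum over preimages. For $k\ge2$ put
\[
\Psi_k=\sum_{|I|=k}\Pi_*(\chi_I\Psi),\qquad V_k=\sum_{|I|=k}\Pi_*(\chi_IV).
\]
These forms are smooth on $\Ob$. From now on we regard $\Omega$ as a domain in $\C^n$ and identify $(n,0)$-forms with functions.

\begin{lemma}\label{functional}
The series $\ell(u)=\sum_{k\ge2}(u,\Psi_k)$ defines a continuous functional on $H^s(\Omega)$. If $u$ and $P_\Omega u$ both belong to $H^s(\Omega)$, then $|\ell(u)|\le C\|u\|$.
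\end{lemma}

\begin{proof}
The Jacobian of $\gamma_I$ is $\Lambda^{-n|I|/2}$. By \eqref{tau} and \eqref{decay}, in the trivialization over $S^*$ the sum defining $\Psi_k$ is dominated by a constant times
\[
G_k=M^k\Lambda^{nk/2}\sum_{|I|=k}\bigl(1+\Lambda^kd(x,x_I)^2+\Lambda^ky\bigr)^{-J}.
\]
The last sum is bounded, by \eqref{sep}, and its integral over $y>0$ is at most $Cm^k\Lambda^{-nk}$. Hence $\|G_k\|\le C(M\sqrt m)^k$.

The field $\partial/\partial(\re\tau)$ is tangent to $\{y=\hP\}$. Each time it falls on $\chi_I\Pi^*u$, it produces a factor $\Lambda^{-k}$. Integrating by parts $p$ times, we get
\begin{equation}\label{osc}
|(u,\Psi_k)|\le C_p\bigl(M\sqrt m\,\Lambda^{-p}\bigr)^k\|u\|_p .
\end{equation}
By interpolation this holds for $p=s$, and the first claim follows from \eqref{param}.

Put $\chi^{(k)}=\sum_{2\le|I|\le k}\chi_I$. By \eqref{PV},
\begin{equation}\label{errors}
\sum_{j\le k}\db\Psi_j=\Pi_*(\db\chi^{(k)}\wedge\Psi),\qquad\sum_{j\le k}(\partial V_j-\Psi_j)=\Pi_*(\partial\chi^{(k)}\wedge V).
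\end{equation}
There are three kinds of terms in $d\chi^{(k)}$.
\begin{itemize}
\item Finitely many fixed terms lie on the necks that enter the $Y_I$ with $|I|=2$. They contribute bounded forms.
\item The terms $e_Id\Theta_I$, and the terms $(\Theta_I-\Theta_{Ij})de_I$ on the neck from $Y_I$ to $Y_{Ij}$, live where $|\tau|\ge c\Lambda^{|I|}$, by \eqref{one}. Those with $|I|=p$ contribute at most $C(mM\Lambda^{n/2-J})^p$ pointwise. This is summable by \eqref{param}.
\item The terms $\Theta_Ide_I$ on the necks that leave the $Y_I$ with $|I|=k$ give forms satisfying \eqref{osc}, by the same proof.
\end{itemize}
So, when tested against forms of class $H^s$, both sides of each identity in \eqref{errors} converge to bounded forms.

Let $h\in H^{s+2}\cap A^2$. As $\partial r\wedge V_j=0$, Stokes' theorem gives $(h,\partial V_j)=0$. The second identity in \eqref{errors} then yields $|\ell(h)|\le C\|h\|$. Let $A\in H^{s+2}\cap(A^2)^\perp$, and write $A=\dbs v$ as in Lemma \ref{kohn}. Then $(A,\Psi_j)=(v,\db\Psi_j)$, and the first identity yields $|\ell(A)|\le C\|v\|\le C\|A\|$. By the density in Lemma \ref{kohn}, both bounds hold with $H^s$ in place of $H^{s+2}$. Apply them to $P_\Omega u$ and $u-P_\Omega u$.
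\end{proof}

The bound by $G_k$ also shows that $\Psi_\infty=\sum\Psi_k$ converges locally uniformly in $\Omega$.

\begin{lemma}\label{notL2}
If $\mu$ is large, then $\Psi_\infty\notin L^2(\Omega)$.
\end{lemma}

\begin{proof}
Let $O\subset\C^{n-1}$ be a small neighborhood of $\{x\in\bigcup_j\gamma_1\gamma_j(\overline{B_2}),\ y=0\}$. Consider the product of the part $0<t<1$ of the end with $O\cap\{y>0\}$. This set lies in $\Omega$. Only words ending in $1$ contribute to $\Psi_\infty$ there, and their cut-offs equal $1$. So $\Psi_\infty$ is holomorphic on this set. Its integral around the end is $F(\zeta)\,d\tau\wedge dz'$, where
\[
F(\zeta)=\sum_{I\text{ ending in }1,\ |I|\ge2}\Lambda^{n|I|/2}\int\alpha(\lambda/\mu)\,e^{i\lambda\tau(\gamma_I^{-1}\zeta)}\Bigl(\oint_I\psi_\lambda\Bigr)\frac{d\lambda}\mu
\]
and $\oint_I$ is taken around the end attached to $Y_I$. If $\Psi_\infty\in L^2$, then $F\in L^2(O\cap\{y>0\})$. The mean value inequality on polydiscs with one radius $cy$ and $n-2$ radii $c\sqrt y$ then gives $|F|\le Cy^{-n/2}$ on a smaller neighborhood.

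Take a word $I$ of length $k$ that ends in $1$, and let $\zeta_I=\gamma_I(i/\mu,0)$, so that $y(\zeta_I)=\Lambda^{-k}/\mu$. By Lemma \ref{tree}(iii), the term of $F(\zeta_I)$ with index $I$ has modulus at least $c(M\Lambda^{n/2})^k$, with $c$ independent of $\mu$. By \eqref{decay}, \eqref{tau} and \eqref{sep}, the other terms contribute at most
\begin{multline*}
C\mu^{-J}\sum_p(M\Lambda^{n/2})^p\sum_{|I'|=p,\ I'\ne I}\bigl(\Lambda^pd(x_I,x_{I'})^2\bigr)^{-J}\\
\le C\mu^{-J}\sum_p(M\Lambda^{n/2})^p\min\{1,\Lambda^{(k-p)(J-n+1)}\}\le C\mu^{-J}(M\Lambda^{n/2})^k .
\end{multline*}
For a fixed large $\mu$, we conclude that $|F(\zeta_I)|\,y(\zeta_I)^{n/2}\ge cM^k$. This is unbounded, since $M>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
Let $\mathcal G=\{u\in H^s:P_\Omega u\in H^s\}$. By Lemma \ref{functional}, there is $u_0\in L^2(\Omega)$ such that the continuous functional $\ell_0=\ell-(\cdot,u_0)$ on $H^s$ vanishes on $\mathcal G$. On $C_0^\infty(\Omega)$ it is the pairing with $\Psi^\sharp=\Psi_\infty-u_0$. This function is holomorphic, because $\mathcal G$ contains $\dbs v$ for all test forms $v$. By Lemma \ref{notL2} it is not zero.

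Choose $w$ with $\Psi^\sharp(w)\ne0$, and a test function $u$ of integral one that is radial about $w$ and supported in a small ball. Then $\ell_0(u)\ne0$. Hence $K_\Omega(\cdot,w)=P_\Omega u\notin H^s$.

Polynomials in $z,\overline z$ are dense in $H^s$, so $P_\Omega(z^a\overline z^b)\notin H^s$ for some multi-indices $a,b$. If $P_\Omega(\overline z^b)\notin H^s$, we take $f=z^b$. Otherwise, for small $c>0$ the map
\[
F(z)=\Bigl(z_1+\frac{c\,z_1z^a}{a_1+1},z_2,\dots,z_n\Bigr)
\]
is biholomorphic near $\Ob$, with Jacobian $1+cz^a$. Let $f=(F^{-1})^b$. The transformation rule for Bergman projections gives
\[
(1+cz^a)\,\bigl(P_{F(\Omega)}\overline f\bigr)\circ F=P_\Omega\bigl((1+cz^a)\overline z^b\bigr)\notin H^s .
\]
We then replace $\Omega$ by $F(\Omega)$. This preserves both the statement about the kernel and the conclusion of Lemma \ref{index}.
\end{proof}

\section{Proof of Proposition \ref{bdry}}\label{sbdry}

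We return to the defining function $r$ of the Introduction. We identify $\partial r$ with $(r_1,\dots,r_n)$ and write $\xi\cdot v=\sum\xi_jv_j$. Put
\[
\mathcal V_\ve=\bigl\{(z,\xi):|r(z)|<\ve,\ \xi\ne0,\ \bigl|\xi/|\xi|-\partial r(z)\bigr|<\ve\bigr\},\qquad\mathcal V_{\ve,R}=\mathcal V_\ve\cap\{1<|\xi|<R\}.
\]
By a disc we mean a map holomorphic near the closed unit disc. We use two classical results.
\begin{itemize}
\item \emph{Poletsky's theorem} \cite{Pol91}. If $E\subset D$ are open subsets of $\C^N$, then the supremum, over discs in $D$ with a given center, of the normalized length of the part of the circle mapped into $E$ is a plurisuperharmonic function of the center.
\item \emph{Carleson's corona theorem} \cite{Car62}. If $f:\mathbb D\to\C^n$ is holomorphic and $0<c\le|f|\le1$, then $f\cdot v=1$ for some holomorphic $v$ with $|v|\le C(n,c)$.
\end{itemize}

\begin{lemma}\label{disc}
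There is $C$ such that for every $R>4$ one can find $\ve>0$ with the following property. If $(z,\xi)$ is a disc in $\mathcal V_{\ve,R}$, and $p$ is the normalized length of $\Gamma=\{|\xi|<2\}\cap\partial\mathbb D$, then $p\le C|\xi(0)|^{-\kappa}$.
\end{lemma}

\begin{proof}
All constants are independent of $R$, of small $\ve$ and of the disc. The function $\log|\xi\cdot\overline{\partial r(z)}|^2$ on $\mathcal V_\ve$ is pluriharmonic and logarithmically homogeneous in $\xi$. So its complex Hessian is $O(|dz|^2+|dz||d[\xi]|)$, where $|d[\xi]|^2$ is the complex Hessian of $\log|\xi|^2$. Thus, for a large $C$, the function
\[
G=\log|\xi|^2-\log|\xi\cdot\overline{\partial r(z)}|^2+C|z|^2
\]
is bounded and $G-\log|\xi|$ is plurisubharmonic.

Let $g$ be holomorphic on $\mathbb D$ with $\re g=\log|\xi|$ on the circle. The maximum principle gives $\re g-C\le\log|\xi|\le\re g$. We apply the corona theorem to $e^{-g}\xi$ and obtain a holomorphic $v$ with
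\[
\xi\cdot v=1,\qquad|v|\le C/|\xi| .
\]

Let $\tau$ be the holomorphic function whose real part is $R^{-\kappa}$ plus the harmonic measure of $\Gamma$, normalized by $\tau(0)=R^{-\kappa}+p$. Then $\sigma=\tau/(1+\tau)$ satisfies
\[
\re\sigma\ge|\sigma|^2,\qquad\re\sigma\ge\frac{\re\tau}{1+\re\tau}\ge\frac{R^{-\kappa}}2 .
\]
Put $w=z-c\sigma v$. By Taylor's formula,
\[
r(w)=-\frac{2c\re\sigma}{|\xi|}+O\Bigl(\frac{c^2|\sigma|^2}{|\xi|^2}\Bigr)+O(\ve).
\]
Fix a small $c>0$, and then take $\ve$ small compared with $cR^{-1-\kappa}$. We get
\[
c\,\frac{\re\sigma}{|\xi|}\le-r(w)\le3c\,\frac{\re\sigma}{|\xi|} .
\]
So $w$ maps $\mathbb D$ into $\Omega$, and near each point of $\Gamma$ its values lie in a fixed compact subset of $\Omega$. Since $-\rho\circ w$ is positive and superharmonic,
\[
p\le-C\rho(w(0))\le C\Bigl(\frac{R^{-\kappa}+p}{|\xi(0)|}\Bigr)^\eta .
\]
If $p\ge R^{-\kappa}$, this gives $p^{1-\eta}\le C|\xi(0)|^{-\eta}$, which is the claim. Otherwise the claim follows from $|\xi(0)|<R$.
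\end{proof}

\begin{proof}[Proof of Proposition \ref{bdry}]
Poletsky's theorem and Lemma \ref{disc} give a plurisuperharmonic function $U$ on $\mathcal V_{\ve,R}$ with $0\le U\le C|\xi|^{-\kappa}$, and $U=1$ for $|\xi|<2$. The function $|\xi|^a(U+R^{-a})$ is at least $2^{-a}$ where $|\xi|<2$ or $|\xi|>R/2$. If $R$ is large, it is less than $2^{-a}$ where $|\xi|=\sqrt R$. Therefore
\[
F(z,\xi)=\inf\bigl\{t^a\bigl(U(z,t\xi)+R^{-a}\bigr):1<t|\xi|<R\bigr\}
\]
is locally an infimum over a fixed compact interval. So $F$ is positive and plurisuperharmonic on $\mathcal V_\ve$, and $F(z,t\xi)=t^{-a}F(z,\xi)$ for $t>0$. After averaging $F(z+b,A\xi)$ over $(b,A)$ near $(0,I)$ in $\C^n\times GL_n(\C)$ and decreasing $\ve$, we may assume that $F$ is smooth. Near $\partial\Omega$, put $\phi(z)=-\log F(z,\partial r(z))$.

Let $X\in\mathcal N$ be based at $z_0$. The function $\sum r_{j\bar k}(z)X_j\overline{X_k}$ has a minimum at $(z_0,X)$ under the constraints $r=0$ and $\sum r_jX_j=0$. So there are Lagrange multipliers $\mu\in\mathbb R$ and $c\in\C$ with
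\[
\sum_kr_{i\bar k}\overline{X_k}=c\,r_i,\qquad\sum_{j,k}r_{ij\bar k}X_j\overline{X_k}=\mu r_i+c\sum_jr_{ij}X_j+\overline c\sum_kr_{i\bar k}\overline{X_k}
\]
for all $i$. For $\zeta\in\C$ near $0$, set
\[
z=z_0+\zeta X,\qquad u=-2\re(\overline c\,\zeta)-(\mu+|c|^2)|\zeta|^2,\qquad\xi=e^u\,\partial r(z).
\]
The two identities say that $\xi_{\bar\zeta}=\xi_{\zeta\bar\zeta}=0$ at $\zeta=0$. By the chain rule, the Laplacian of $F(z,\xi)=e^{-au-\phi(z)}$ at $0$ is nonpositive. That is,
\begin{equation}\label{selfb}
(au+\phi(z))_{\zeta\bar\zeta}\ge|(au+\phi(z))_\zeta|^2\qquad\text{at }\zeta=0 .
\end{equation}
On the other hand, $e^{-u}\xi_{\bar\zeta}\cdot\overline{\partial r(z)}=u_{\bar\zeta}-\overline{\omega_z(X)}$. The left side and its $\zeta$-derivative vanish at $0$. Hence $u_\zeta(0)=\omega(X)$ and $u_{\zeta\bar\zeta}(0)=\mathcal H_\omega(X)$, and \eqref{selfb} becomes $Q_{a\omega+\partial\phi}(X)\ge0$.
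\end{proof}

\section{Proof of Theorems \ref{pos} and \ref{main}}\label{spos}

We follow the twisting idea of \cite{BeCh00}, with the weight replaced by a tangential operator of order $s$. That the D'Angelo form governs the resulting commutators is due to Boas and Straube \cite{BoSt93}. It is combined with the Liu--Yum inequality in \cite{LiSt}.

We identify a $(0,1)$-form $v=\sum v_jd\overline z_j$ with the vector $(v_j)$. For a smooth $(1,0)$-form $\beta$, let $D_\beta=\db+\overline\beta\wedge{}$, so that $D_\beta^*v=\dbs v+\beta(v)$. The Morrey--Kohn--H\"ormander inequality for this connection is
\begin{equation}\label{mkh}
2\int_\Omega\mathcal H_\beta(v)\le\|D_\beta v\|^2+\|D^*_\beta v\|^2,\qquad v\in\operatorname{Dom}\db\cap\operatorname{Dom}\dbs .
\end{equation}
It follows from the usual integration by parts \cite[Chapter 2]{Str10}, with the commutator $[\partial_j-\beta_j,\partial_{\bar k}+\overline{\beta_k}]=\partial_j\overline{\beta_k}+\partial_{\bar k}\beta_j$. The form $\beta$ need not be closed.

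Fix $s>0$ and a thin collar $\mathcal C=\{-\ve<r<0\}$. Let $L_n=\sum r_{\bar j}\,\partial/\partial z_j$ and $T=i(L_n-\overline{L_n})$, so that $\overline{L_n}=\partial_r+\frac i2T$. Complete $L_n$ locally to an orthonormal frame $L_1,\dots,L_n$. A \emph{tangential operator} is a smooth family of classical pseudodifferential operators on the level sets of $r$. We call a tangential operator of order zero \emph{negligible} if its principal symbol vanishes wherever the symbols $\sigma(L_j)$, $j<n$, all vanish.

On tangential forms of each degree, choose a self-adjoint tangential operator $E\ge1$ with the scalar principal symbol $\bigl(|\sigma(T)|^2+\sum_{j<n}|\sigma(L_j)|^2\bigr)^{s/2}$. Extend it to all forms by $E(u+\db r\wedge u')=Eu+\db r\wedge Eu'$. We claim that
\begin{equation}\label{conj}
E\,\db\,E^{-1}=D_{-s\omega}+R_1,\qquad E^{-1}\db\,E=D_{s\omega}+R_2,
\end{equation}
with $R_1$ and $R_2$ negligible. Indeed, $E$ commutes with $\db r\wedge{}$, so $[\db,E]$ is tangential of order $s$. For $X=\overline{L_j}$, $1\le j\le n$, the field $[X,T]$ is tangent to the level sets, and
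\[
\partial r([X,T])=i\sum_kr_kX(r_{\bar k})=-i\sum_kr_{\bar k}X(r_k)=\overline\omega(X)\,\partial r(T).
\]
Thus $[X,T]=\overline\omega(X)T$ modulo complex tangential fields. At the points where all $\sigma(L_j)$, $j<n$, vanish, the symbol of $E$ agrees with $|\sigma(T)|^s$ to first order. So the principal symbol of $[\db,E]$ there is $s|\sigma(T)|^s\,\overline\omega\wedge{}$, which proves \eqref{conj}.

\begin{lemma}\label{seq}
Let $u_k$ be functions or $(0,1)$-forms, supported in $\{r\ge-\ve/2\}$, that tend weakly to $0$ in $L^2$. Assume that $\db u_k$ is bounded in $L^2$. For forms, assume also that $u_k\in\operatorname{Dom}\dbs$ and that $\dbs u_k$ is bounded.
\begin{enumerate}[\rm(i)]
\item If $R$ is negligible, then $\|Ru_k\|\to0$.
\item Let the $u_k$ be forms, and let $B$ be a continuous Hermitian form on $\Ob$ that is positive on $\mathcal N$. If $\limsup\int_\Omega B(u_k)\le0$, then $\|u_k\|\to0$.
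\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Morrey--Kohn formula, all $\overline{L_j}u_k$ are bounded in $L^2$. In particular $\partial_ru_k$ is bounded in the tangential Sobolev norm of order $-1$. By compactness, $u_k\to0$ in every tangential norm of negative order. By interpolation, $\overline{L_j}u_k\to0$ in the tangential norm of order $-1$ for $j<n$. The same holds for $L_ju_k$, because $|\sigma(L_j)|=|\sigma(\overline{L_j})|$, so that the two squared norms differ by at most a constant times the squared tangential norm of $u_k$ of order $-\frac12$. Locally $R=B_0+\sum_{j<n}(B_jL_j+B_j'\overline{L_j})$, with $B_j$ and $B_j'$ tangential of order $-1$. This gives (i).

(ii) Let $F_M=M\partial\db r+\frac12M^2|\partial r|^2$. H\"ormander's inequality with the weight $\varphi=e^{Mr}/4$ gives
\[
\int_\Omega\varphi e^{-\varphi}F_M(u_k)\le\|\db u_k\|^2+2\|\dbs u_k\|^2\le C .
\]
Choose $c>0$ with $B>c$ on $\mathcal N$. On unit vectors over $\partial\Omega$, pseudoconvexity shows that $F_M\ge-C_0$ with $C_0$ independent of $M$, and that $F_M\to\infty$ uniformly on $\{B\le c\}$. Given $A>0$, we therefore have $F_M\ge A(c-B)-C_0$ on these vectors for large $M$. By interior ellipticity $u_k\to0$ in $L^2_{\rm loc}(\Omega)$, so only the boundary values of the coefficients matter in the limit. Hence $\limsup\int(c|u_k|^2-B(u_k))\le C/A$. Let $A\to\infty$.
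\end{proof}

\begin{proposition}\label{reg}
Let $s>0$, $\beta_1=2s\omega+\partial\phi_1$ and $\beta_2=\partial\phi_2$, with real $\phi_1,\phi_2\in C^\infty(\Ob)$. If $Q_{\beta_1}+Q_{\beta_2}>0$ on $\mathcal N$, then $P_\Omega$ is bounded on $H^s(\Omega)$.
\end{proposition}

\begin{proof}
Take $t_0$ as in Lemma \ref{kohn}. On $H^s\cap A^2$ consider the norm continuous family
\[
S_th=P_{t_0}\bigl(e^{(t_0-t)|z|^2}h\bigr),\qquad0\le t\le t_0 .
\]
Each $S_t$ is invertible on $A^2$, and $S_{t_0}=I$. It suffices to show that each $S_t$ is bounded below on $H^s\cap A^2$. Then $S_0$ is invertible on this space by the method of continuity, and $P_\Omega=S_0^{-1}P_{t_0}e^{t_0|z|^2}$ is bounded on $H^s$.

Suppose that some $S_t$ is not bounded below. Then there are $h_k\in H^{s+2}\cap A^2$ with $\|h_k\|_s=1$ and $\|S_th_k\|_s\to0$. In particular $\|h_k\|\to0$. The functions
\[
A_k=e^{-t|z|^2}h_k-e^{-t_0|z|^2}S_th_k
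\]
are orthogonal to $A^2$, and they tend to $0$ in $L^2$ and in $C^\infty_{\rm loc}(\Omega)$.

Put $W=e^{\phi_1+t|z|^2}$, and consider the Hilbert norm
\[
\|v\|_*^2=\int_{\mathcal C}W|Ev|^2+\int_{\Omega\setminus\mathcal C}|v|^2
\]
on $(0,1)$-forms. By Lemma \ref{kohn}, the equation $\dbs v=A_k$ has solutions of finite norm. Let $v_k$ be the solution of least norm. After dividing $h_k$, $A_k$ and $v_k$ by a number not less than $1$, we may assume that
\begin{equation}\label{norm}
\|h_k\|_s+\|v_k\|_*=1 .
\end{equation}
A weak limit of the $v_k$ lies in $\ker\dbs$ and is $*$-orthogonal to it. So $v_k\to0$ weakly.

The form $v_k$ is $*$-orthogonal to $\dbs b$ for all test forms $b$ in $\mathcal C$. Hence $\db(EWEv_k)=0$ in $\mathcal C$. By \eqref{conj} and its adjoint,
\begin{equation}\label{three}
(D_{-s\omega}+R_1)Eh_k=0,\quad(D_{s\omega}+R_2)(WEv_k)=0,\quad(D^*_{s\omega}+R_2^*)Ev_k=EA_k .
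\end{equation}
The last equation holds when tested against functions that are smooth up to $\partial\Omega$, since $E$ preserves such functions. So $Ev_k$ satisfies the boundary condition of $\operatorname{Dom}\dbs$. Also $EA_k-e^{-t|z|^2}Eh_k\to0$ in $L^2(\mathcal C)$. Interior ellipticity of the last two equations in \eqref{three} shows that $Ev_k$, and hence $v_k$, tends to $0$ in $C^\infty_{\rm loc}(\mathcal C)$.

Let $\chi(r)$ be a cut-off that is supported in $\{r\ge-\ve/2\}$ and equals $1$ near $\partial\Omega$. Set
\begin{gather*}
\beta=\tfrac12(\beta_1+\beta_2),\qquad\gamma=\tfrac12(\beta_1-\beta_2),\qquad\varsigma=\tfrac t2\partial|z|^2,\\
H_k=\chi\,e^{(\phi_1-\phi_2-t|z|^2)/2}Eh_k,\qquad V_k=\chi\,e^{(\phi_1-\phi_2+t|z|^2)/2}Ev_k .
\end{gather*}
By \eqref{three}, these sequences satisfy the hypotheses of Lemma \ref{seq}. Part (i) of that lemma turns \eqref{three} into
\begin{equation}\label{limit}
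D_{\varsigma-\gamma}H_k\to0,\qquad D_{\varsigma+\beta}V_k\to0,\qquad D^*_{\varsigma+\gamma}V_k-H_k\to0\qquad\text{in }L^2 .
\end{equation}
The first and third relations give
\[
\|D^*_\varsigma V_k\|^2-\|\gamma(V_k)\|^2=\re\bigl(D^*_{\varsigma+\gamma}V_k,D^*_{\varsigma-\gamma}V_k\bigr)=\re(D_{\varsigma-\gamma}H_k,V_k)+o(1)=o(1).
\]
Since $\mathcal H_\varsigma\ge0$, the second relation and \eqref{mkh} for $\varsigma+\beta$ now give
\[
2\int_\Omega\mathcal H_\beta(V_k)\le\|D^*_\varsigma V_k+\beta(V_k)\|^2+o(1)\le2\|\gamma(V_k)\|^2+2\|\beta(V_k)\|^2+o(1).
\]
By the parallelogram law, this says that $\int(Q_{\beta_1}+Q_{\beta_2})(V_k)\le o(1)$. Lemma \ref{seq}(ii) yields $\|V_k\|\to0$. Then $\|D^*_\varsigma V_k\|\to0$, and $\|H_k\|\to0$ by \eqref{limit}.

For holomorphic $h$ we have $\partial_rh=-\frac i2Th$, so $\|h\|_s\le C(\|\chi Eh\|+\|h\|)$. Thus $\|h_k\|_s\to0$. Next, $\dbs((1-\chi)v_k)=(1-\chi)A_k+\partial\chi(v_k)$ tends to $0$ in $C^\infty(\Ob)$. By Lemma \ref{kohn} it equals $\dbs v_k'$ with $\|v'_k\|_*\to0$. By minimality, $\|v_k\|_*\le\|\chi v_k+v_k'\|_*\to0$. This contradicts \eqref{norm}.
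\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
Let $\beta_2=c\,\partial|z|^2$, with $c>0$ so small that $Q_{\beta_2}\ge c/2$ on $\mathcal N$. Choose $\theta\in(0,1)$ with $\theta\,Q_{(\kappa+1)\omega}>-c/2$ on $\mathcal N$. Then choose $a\in(0,\kappa)$ such that
\[
2s_\Omega:=(1-\theta)a+\theta(\kappa+1)>\kappa .
\]
With $\phi$ from Proposition \ref{bdry}, put $\beta_1=(1-\theta)(a\omega+\partial\phi)+\theta(\kappa+1)\omega$. Since $Q_\beta$ is concave in $\beta$, we have $Q_{\beta_1}+Q_{\beta_2}>0$ on $\mathcal N$. By Proposition \ref{reg} and interpolation, $P_\Omega$ is bounded on $H^s$ for $0\le s\le s_\Omega$.

The passage to \eqref{smooth} is in the spirit of \cite{HMS14,Thu19}. By Bell's construction \cite{Bel81}, for every $p$ there is a $(0,1)$-form $u$, smooth on $\Ob$ and zero on $\partial\Omega$, such that $g_p=g-\dbs u$ vanishes to order $p$ on $\partial\Omega$. Let $\overline f\in A^2$. Then $fg-fg_p=-\sum\partial_j(fu_j)$. Since $|u|\le C\delta_\Omega$, a cut-off argument shows that this function is orthogonal to $A^2$. So $P_\Omega(fg)=P_\Omega(fg_p)$. The Cauchy estimates give
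\[
|\nabla^jf|\le C\delta_\Omega^{-j-k-2n}\int_\Omega|f|\,\delta_\Omega^k .
\]
For $p\ge s+k+2n+1$ we conclude that $\|P_\Omega(fg)\|_s\le C\|fg_p\|_s\le C\int_\Omega|f|\delta_\Omega^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{pos}, (a) implies (b) and (c), for every $n$ and $\eta$. Each of (b) and (c) implies that $P_\Omega$ maps $C^\infty(\Ob)$ into $H^s(\Omega)$, which gives (d) and (e). If $\eta\le1-1/n$, then $\kappa\le n-1$, and the maximum in Theorem \ref{neg} equals $\kappa/2$. So each of (d) and (e) implies (a). For the necessity of (a) in the last assertion, take $n\ge1/(1-\eta)$.
\end{proof}

\end{document}
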